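\documentclass[11pt]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\wx}{\langle x\rangle}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}

\title[Continuous initial data]{The Dominant Energy Condition and the Positive Mass Theorem for Continuous Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

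\begin{document}

\begin{abstract}
We show that the dominant energy condition is closed under uniform convergence of initial data sets $(g,k)$. We then prove the spacetime positive mass inequality $E\ge|P|$, in every dimension $n\ge3$, for data that are only continuous and decay only in $C^0$. On a spin manifold, $E=0$ forces the data to be a slice of Minkowski space. This happens in particular if
$$
|g-\delta|=o(r^{2-n}),\qquad |k|=O(r^{-n/2-\eps}),
$$
and both exponents are sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An initial data set consists of a Riemannian metric $g$ and a symmetric two-tensor $k$ on a manifold of dimension $n\ge3$. Let $\pi=k-(\tr_gk)g$, with both indices raised. The energy and momentum densities are given by
$$
2\mu=R_g+(\tr_gk)^2-|k|_g^2,\qquad J=\dv_g\pi,
$$
and the dominant energy condition is $\mu\ge|J|_g$. By the spacetime positive mass theorem, the ADM energy and momentum of a complete asymptotically flat data set obeying this condition satisfy $E\ge|P|$. After the work of Schoen--Yau \cite{SY} on $E\ge0$, this was proved by Witten \cite{Witten,PT} for spin manifolds and by Eichmair--Huang--Lee--Schoen \cite{EHLS} for $n\le7$. Hirsch--Khuri--Lesourd--Zhang \cite{HKLZ}, building on Brendle--Wang \cite{BW}, proved it in all dimensions.

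When $k=0$ the condition reduces to $R_g\ge0$, and much of the theory has turned out to need no derivatives of the metric. Gromov \cite{Gromov} proved that lower bounds for scalar curvature survive uniform limits, and Bamler \cite{Bamler} reproved this by Ricci flow. Burkhardt-Guim \cite{BG1,BG2} defined scalar curvature bounds and a mass for continuous metrics, and Mazurowski--Yao \cite{MY2} proved a positive mass theorem for continuous metrics on $\R^3$. Gromov's conjecture \cite[Section~3.11]{Four} that $R_g\ge0$ and $|g-\delta|=o(r^{2-n})$ imply flatness was settled in \cite{YZ,MY2} for $n=3$ and in \cite{CLW} for $n\ge4$.

All of these results are time-symmetric. For $k\ne0$ there is a new obstacle. The vector $J$ contains the product of $\pi$ with the Christoffel symbols of $g$. This product has no meaning for continuous data, even as a distribution, and it is not stable under uniform convergence. One is led to the spacetime form of Gromov's problems.

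\begin{question}\label{q}
Is the dominant energy condition preserved by uniform limits of $(g,k)$? Do the spacetime positive mass theorem and the rigidity of Minkowski space hold without any assumption on the derivatives of $g$ and $k$?
\end{question}

Let $g$, $k$ and a function $\kappa$ be continuous. We say that $\mu-|J|\ge\kappa$ holds \emph{weakly} if every point has a neighborhood on which $(g,k)$ is the uniform limit of smooth data $(g_j,k_j)$ with $\mu_j-|J_j|\ge\kappa-\eps_j$ and $\eps_j\to0$. Our first theorem answers the first question.

\begin{theorem}\label{thm:limit}
If $(g,k)$ is smooth and $\mu-|J|\ge\kappa$ holds weakly, then it holds pointwise. In particular, a smooth locally uniform limit of smooth data satisfying the dominant energy condition satisfies it as well.
\end{theorem}

Now let $M$ be a connected oriented manifold without boundary in which the complement of a compact set is identified with $\{x\in\R^n:|x|>1\}$. Write $r=|x|$ and $\omega=|S^{n-1}|$. For $\varphi\in C_c^\infty(\R^n)$ equal to $1$ on a large ball, define the averaged charges
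\begin{align*}
\sE(g;\varphi)&=\frac1{2(n-1)\omega}\int(g_{ij}-\delta_{ij})(\partial_i\partial_j\varphi-\delta_{ij}\Delta\varphi)\,dx,\\
\sP^i(\pi;\varphi)&=-\frac1{(n-1)\omega}\int\pi^{ij}\partial_j\varphi\,dx .
\end{align*}
Fix a smooth radial function $0\le\eta\le1$ that equals $1$ for $r\le1$ and $0$ for $r\ge2$, and put $\eta_L(x)=\eta(x/L)$. For differentiable data, $\sE(g;\eta_L)$ and $\sP(\pi;\eta_L)$ are averages of the ADM surface integrals over the radii in $[L,2L]$. The first is the kind of $C^0$ mass introduced in \cite{BG2}.

\begin{theorem}\label{thm:main}
Let $(g,k)$ be continuous data on $M^n$, $n\ge3$, such that $\mu-|J|\ge0$ weakly and
\begin{equation}\label{eq:decay}
|g-\delta|+r|k|=O(r^{-\tau}),\qquad \tau>\tfrac{n-2}2 .
\end{equation}
Suppose that $\limsup_{L\to\infty}\sE(g;\eta_L)<\infty$.
\begin{enumerate}
\item The limits $E=\lim\sE(g;\eta_L)$ and $P=\lim\sP(\pi;\eta_L)$ exist, do not depend on $\eta$, and satisfy $E\ge|P|$.
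\item If $M$ is spin and $E=0$, then $(M,g,k)$ is a slice of Minkowski space. That is, there is a locally bi-Lipschitz homeomorphism of $M$ onto an entire spacelike $C^{1,1}_{\rm loc}$ graph in $\R^{1,n}$ which pulls back the induced metric and second fundamental form to $g$ and $k$ almost everywhere. This map is smooth if $(g,k)$ is.
\end{enumerate}
\end{theorem}

The spin hypothesis is automatic for $n=3$ and for $M=\R^n$. We obtain a spacetime version of Gromov's rigidity conjecture, with the endpoint rate for the metric.

\begin{corollary}\label{cor}
Let $(g,k)$ be continuous data on a spin manifold $M^n$ with $\mu-|J|\ge0$ weakly. If $|g-\delta|=o(r^{2-n})$ and $|k|=O(r^{-n/2-\eps})$ for some $\eps>0$, then $(M,g,k)$ is a slice of Minkowski space.
\end{corollary}

Neither rate can be relaxed to its borderline $O$-form. The metric $\bigl(1+(1+r^2)^{(2-n)/2}\bigr)^{4/(n-2)}\delta$ on $\R^n$ has positive scalar curvature and differs from $\delta$ by $O(r^{2-n})$. For the second rate, take the following smoothed Painlev\'e--Gullstrand data: $g=\delta$ and $k=\partial^2f$, where $\partial f=(1+r^2)^{-n/4}x$. Then
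$$
J=0,\qquad 2\mu=n(n-1)(1+r^2)^{-n/2-1}>0,\qquad |k|=O(r^{-n/2}).
$$
Since $\sE(g;\eta_L)=0$ here, Theorem~\ref{thm:main}(2) also fails for $\tau=(n-2)/2$.

We do not prove rigidity on non-spin manifolds. Nor do we treat the case $E=|P|>0$, or the rate $|k|=o(r^{-n/2})$.

\subsection{Relation with earlier low-regularity results}
Besides \cite{MY2}, positive mass theorems for continuous metrics were proved by Burkhardt-Guim \cite{BG3} for small perturbations of $\R^n$, and by Fogagnolo--Gatti--Pluda \cite{FGP} for the isoperimetric mass in dimension three. Chu--Lee--Wan \cite{CLW} combine Ricci--DeTurck flow with a conformal deformation, as we do. Their rigidity theorem for $k=0$ needs no spin structure, so it is not contained in Corollary~\ref{cor}. The distributional theorems of Lee--LeFloch \cite{LL} and LeFloch \cite{LeF}, and the spacetime version of Shibuya \cite{Shibuya}, require first derivatives of the metric. We know of no earlier answer to either part of Question~\ref{q} with $k\ne0$.

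\subsection{Relation with the work of You--Zhang}
Our handling of infinity resembles that of You--Zhang \cite{YZ}, who refined a method of Mazurowski--Yao \cite{MY1}. They write the Laplacian as $\dv((I-B)\nabla\,\cdot\,)$ and expand its Green function scale by scale. The expansion contains a dipole whose coefficient may diverge. Their observation is that convergence is not needed. At each scale the dipole lies exactly in the kernel of the linearized averaged mass functional, so it enters only through a quadratic remainder, which is negligible.

Here the analogue of the dipole is the corrector $\xi$ that makes the coordinates harmonic. It solves $\Delta\xi=\dv(B+B\partial\xi)$. At scale $L$ its gradient may be far larger than the mass scale $L^{2-n}$, and it has no asymptotic expansion. As in \cite{YZ}, we cancel it exactly at each scale and estimate only its square. The cancellation itself is the classical gauge invariance of the ADM integrand \cite{Bartnik}. The other ingredient of \cite{YZ}, the Green function monotonicity formula, requires $n=3$ and $R_g\ge0$.

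\subsection{Proof strategy}
The main new tool is a heat equation for $\pi$ coupled to the Ricci flow. Under the Lichnerowicz heat equation, the evolution of $J$ contains terms $\nabla\Ric*\pi$, which we cannot control. One explicit zeroth-order term removes all of them and leaves
$$
(\partial_t-\Delta)J=\Ric*\nabla\pi .
$$
The term $2|\Ric|^2$ in the evolution of $R_g$ absorbs this error. Hence $R_g-2|J|$ is a supersolution of the heat equation up to $C|\nabla\pi|^2$. This last quantity is controlled by the $C^0$ norm of the data, through the estimates of Koch--Lamm \cite{KL}. Theorem~\ref{thm:limit} follows.

For Theorem~\ref{thm:main} we run the flow for a short time. The result is smooth at unit scale, but its derivatives decay no faster than the data do. This is just enough to construct harmonic coordinates and to apply the cancellation above. In these coordinates a finite energy forces $\partial g\in L^2$. We can then approximate the data by classical data that satisfy the dominant energy condition and have nearly the same charges.

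\subsection{Organization}
Section~\ref{sec:flow} constructs the flow. Section~\ref{sec:dec} propagates the energy condition and proves Theorem~\ref{thm:limit}. Section~\ref{sec:charges} studies the charges, Section~\ref{sec:density} proves the approximation result, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Three analytic lemmas are deferred to the appendices.

\section{Basic setup and the coupled flow}\label{sec:flow}

Let $\bar g$ be a smooth metric on $M$ equal to $\delta$ near infinity, with connection $D$ and Laplacian $\bar\Delta$. The connection of $g$ is $\nabla$. Let $\wx\ge1$ be smooth and equal to $r$ near infinity. We write
$$
2^*=\tfrac{2n}{n-2},\qquad \|f\|_*=\|f\|_{L^1}+\|f\|_{L^\infty},\qquad Q_g(\pi)=|\pi|_g^2-\tfrac1{n-1}(\tr_g\pi)^2,
$$
so that
\begin{equation}\label{eq:S}
2(\mu-|J|)=R_g-2|J|-Q_g(\pi).
\end{equation}
Functions on $M$ that vanish at infinity satisfy the Sobolev inequality $\|u\|_{L^{2^*}}\le C\|Du\|_{L^2}$.

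Let $\Delta_L$ be the Lichnerowicz Laplacian, let $W^l=g^{ij}(\Gamma^l_{ij}-\bar\Gamma^l_{ij})$, and set
$$
\Theta^{ij}=4\bigl(R^i_l\pi^{lj}+R^j_l\pi^{li}\bigr)-R_g\pi^{ij}-2R_{ab}\pi^{ab}g^{ij}.
$$
We study the following system for a metric $g$, a contravariant symmetric tensor $\pi$, and a function $z$:
\begin{equation}\label{eq:flow}
\begin{aligned}
\partial_tg&=-2\Ric+\mathcal L_Wg,\\
\partial_t\pi&=\Delta_L\pi+\Theta+\mathcal L_W\pi,\\
\partial_tz&=g^{ab}D_aD_bz-C_*|\nabla\pi|_g^2 .
\end{aligned}
\end{equation}
The function $z$ will serve as a lower bound for $R_g-2|J|$.

\begin{lemma}\label{lem:sub}
There is $C_*=C_*(n)$ such that, for every smooth solution of \eqref{eq:flow} and every $\eps>0$, the function
$$
v_\eps=z-R_g+2\bigl(\sqrt{|J|^2+\eps^2}-\eps\bigr)
$$
satisfies $(\partial_t-g^{ab}D_aD_b)v_\eps\le0$.
\end{lemma}

\begin{proof}
The Lie derivatives add $W\cdot\nabla$ to the time derivatives of $R_g$ and $|J|^2$, and $\Delta_g+W\cdot\nabla=g^{ab}D_aD_b$ on functions. We may therefore compute along the Ricci flow, with $\partial_t\pi=\Delta_L\pi+\Theta$.

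From $\partial_t\Gamma^i_{jl}=\nabla^iR_{jl}-\nabla_jR^i_l-\nabla_lR^i_j$ we get
$$
\partial_tJ^i=\nabla_j\partial_t\pi^{ij}+\pi^{jl}\bigl(\nabla^iR_{jl}-2\nabla_jR^i_l\bigr)-\pi^{il}\nabla_lR_g .
$$
Commuting derivatives and using the contracted Bianchi identity gives Lichnerowicz's formula
$$
\nabla_j(\Delta_L\pi)^{ij}=\Delta J^i-R^i_lJ^l+\pi^{jl}\bigl(\nabla^iR_{jl}-2\nabla_jR^i_l\bigr).
$$
Finally, since $\nabla_jR^j_l=\frac12\nabla_lR_g$,
$$
\nabla_j\Theta^{ij}=-2\pi^{jl}\bigl(\nabla^iR_{jl}-2\nabla_jR^i_l\bigr)+\pi^{il}\nabla_lR_g+\Ric*\nabla\pi .
$$
In the sum, all derivatives of the curvature cancel. Hence $|(\partial_t-\Delta)J|\le C|\Ric||\nabla\pi|$. By Kato's inequality and $|J|\le C|\nabla\pi|$,
$$
(\partial_t-\Delta)\sqrt{|J|^2+\eps^2}\le C_n|\Ric||\nabla\pi|.
$$
Since $(\partial_t-\Delta)R_g=2|\Ric|^2$, the lemma holds with $C_*=C_n^2/2$.
\end{proof}

We use weighted versions of the norms of \cite{KL}. For tensors on $M\times(0,T]$ and $\beta\ge0$, put
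\begin{align*}
\|f\|_{Y_1^\beta}&=\sup\wx^\beta\Bigl(s^{-\frac n2}\|f\|_{L^2(B_s(x)\times(0,s^2))}+s^{\frac2{n+4}}\|f\|_{L^{n+4}(B_s(x)\times(s^2/2,s^2))}\Bigr),\\
\|f\|_{Y_0^\beta}&=\sup\wx^\beta\Bigl(s^{-n}\|f\|_{L^1(B_s(x)\times(0,s^2))}+s^{\frac4{n+4}}\|f\|_{L^{(n+4)/2}(B_s(x)\times(s^2/2,s^2))}\Bigr),\\
\|u\|_{X^\beta}&=\|\wx^\beta u\|_{L^\infty}+\|Du\|_{Y_1^\beta}.
\end{align*}
The suprema run over $x\in M$ and $0<s^2\le T$. By H\"older's inequality,
\begin{equation}\label{eq:product}
\|f_1f_2\|_{Y_0^{\beta+\gamma}}\le\|f_1\|_{Y_1^\beta}\|f_2\|_{Y_1^\gamma},\qquad \|1\|_{Y_1^0}\le C\sqrt T .
\end{equation}
Call a triple $(g,\pi,z)$ on $M$ \emph{tame} if it is smooth and equals $(\bar g,0,0)$ outside a compact set.

\begin{proposition}\label{prop:flow}
There is $\eps_0=\eps_0(n)>0$ with the following property. Let $(g_0,\pi_0,z_0)$ be continuous, with $|g_0-\bar g|\le\eps_0$ and
$$
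|g_0-\bar g|\le C\wx^{-\tau},\qquad|\pi_0|\le C\wx^{-\tau-1},\qquad|z_0|\le C\wx^{-2\tau-2}
$$
for some $\tau>0$. Then \eqref{eq:flow} has a smooth solution on some $M\times(0,T]$, $T\le1$, such that, with $h=g-\bar g$:
\begin{enumerate}
\item It converges uniformly to $(g_0,\pi_0,z_0)$ as $t\to0$, and $|h|\le C_n\eps_0$.
\item The norms $\|h\|_{X^\tau}$, $\|\pi\|_{X^{\tau+1}}$, $\|z\|_{X^{2\tau+2}}$ are finite, and
\begin{equation}\label{eq:der}
|D^jh|+\wx|D^j\pi|\le C_jt^{-j/2}\wx^{-\tau}\qquad(j\ge0).
\end{equation}
\item If tame triples converge uniformly to $(g_0,\pi_0,z_0)$, then eventually their solutions exist and are smooth on $M\times[0,T]$. They converge to the given solution in $C^\infty_{\rm loc}(M\times(0,T])$, and they satisfy $|z|+|R_g|+2|J|\le A/t$ with a common constant $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $*$ denotes contractions whose coefficients are smooth functions of $h$. The symbol $\mathcal R$ denotes such contractions of the curvature of $\bar g$; they are bounded and compactly supported. Moving one derivative off each term that contains $D^2h$, $D^2\pi$ or $D^2z$, we can write \eqref{eq:flow} as
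\begin{equation}\label{eq:structure}
\begin{aligned}
(\partial_t-\bar\Delta)h&=D\cdot(h*Dh)+Dh*Dh+\mathcal R,\\
(\partial_t-\bar\Delta)\pi&=D\cdot(h*D\pi+Dh*\pi)+Dh*D\pi+(Dh*Dh+\mathcal R)*\pi,\\
(\partial_t-\bar\Delta)z&=D\cdot(h*Dz)+Dh*Dz-C_*|D\pi+Dh*\pi|_g^2 .
\end{aligned}
\end{equation}

Suppose first that the data are tame and $|g_0-\bar g|\le2\eps_0$. For small $\eps_0$, the first equation has a solution that is smooth with bounded derivatives on $M\times[0,T]$, where $T$ depends only on $\bar g$, and $|D^jh|\le C_j(\bar g)t^{-j/2}$; see \cite{Shi} and \cite[Theorem~1.1]{Simon}. The other two equations are then linear with smooth bounded coefficients, and have solutions of the same regularity.

As long as $\|h\|_{X^0}$ is below a dimensional constant and $T$ is small, each line of \eqref{eq:structure} is a linear system to which Lemma~\ref{lem:KL} applies. The first line gives $\|h\|_{X^0}\le C_n\eps_0+C(\bar g)T$. This norm depends continuously on $T$ and tends to $\|g_0-\bar g\|_{L^\infty}$ as $T\to0$. Hence $\|h\|_{X^0}\le C_n\eps_0$ up to a time depending only on $\bar g$.

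We now apply Lemma~\ref{lem:KL} to the three lines in turn, with $\beta=\tau$, $\tau+1$, $2\tau+2$, using \eqref{eq:product} for the source in the last line. This bounds the three norms in (2) by the weighted supremum norms of the data. Interior Schauder estimates on the cylinders $B_{\sqrt t}(x)\times[t/2,t]$ give \eqref{eq:der}, and similar bounds for $z$. The same argument with $\beta=0$ gives the constant $A$, depending only on $\bar g$ and the supremum norms of the data.

Next take two tame solutions. The difference of the metrics solves a system as in Lemma~\ref{lem:KL} with no source. The differences of the tensors $\pi$, and then of the functions $z$, solve such systems with sources bounded by the $X^0$ norms of the preceding differences. So the solution depends Lipschitz continuously in $X^0$ on the data in $L^\infty$, uniformly on bounded sets.

Continuous data as in the statement are uniform limits of tame triples obeying the same weighted bounds, up to a factor. Passing to the limit proves all the assertions.
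\end{proof}

\section{Propagation of the energy condition}\label{sec:dec}

For a solution given by Proposition~\ref{prop:flow}, put $v=z-R_g+2|J|$. Then $v_\eps\le v\le A/t$, and $v_\eps\to v$ as $\eps\to0$.

\begin{proposition}\label{prop:local}
Suppose that near a point $p$ the data $(g_0,\pi_0)$ satisfy $\mu-|J|\ge\kappa$ weakly, and that $z_0\le2\kappa+Q_{g_0}(\pi_0)$ there. Then $v\le Ct$ on a neighborhood of $p$.
\end{proposition}

\begin{proof}
Using a cutoff, choose tame triples that converge uniformly to $(g_0,\pi_0,z_0)$ and whose first two entries agree, on a fixed closed ball about $p$, with the approximations in the definition of the weak inequality. Let $v^j$ be the corresponding functions. By \eqref{eq:S}, $v^j\le\eps_j'$ on that ball at $t=0$, where $0\le\eps'_j\to0$.

Apply Lemma~\ref{lem:barrier} to $v^j_\eps-\eps_j'$, with a function $d$ that is positive exactly on the open ball. Letting $\eps\to0$, we get $v^j\le\eps_j'+Ct$ on a smaller ball, with $C$ independent of $j$. Now let $j\to\infty$ and use Proposition~\ref{prop:flow}(3).
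\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Fix $p$ and $\eps>0$, and choose coordinates with $g(p)=\delta$. There is a tame triple on $(\R^n,\bar g=\delta)$ such that $|g_0-\delta|\le\eps_0$, such that $(g_0,\pi_0)=(g,\pi)$ and $z_0\le2\kappa+Q_g(\pi)$ near $p$, and such that $z_0\ge2\kappa+Q_g(\pi)-\eps$ at $p$. Its solution is smooth up to $t=0$. So Proposition~\ref{prop:local} gives $v(p,0)\le0$. By \eqref{eq:S}, this says $2(\mu-|J|)\ge2\kappa-\eps$ at $p$.
\end{proof}

From now on $(g,k)$ is as in Theorem~\ref{thm:main}. We may decrease $\tau$ so that $\tau<n-2$. Choose $\bar g$ with $|g-\bar g|\le\eps_0$, and let $(g_t,\pi_t,z_t)$ be the solution with initial value $(g,\pi,Q_g(\pi))$.

\begin{proposition}\label{prop:global}
For $0<t\le T$ we have
\begin{equation}\label{eq:global}
R_{g_t}-2|J_t|\ge z_t\ge-C\wx^{-2\tau-2}.
\end{equation}
Consequently $\mu_t-|J_t|\ge-f_t$, where $f_t\ge0$ is continuous and $\|f_t\|_*\to0$ as $t\to0$.
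\end{proposition}

\begin{proof}
By Proposition~\ref{prop:local}, $\limsup_{t\to0}\sup_Kv\le0$ for every compact set $K$. Apply Lemma~\ref{lem:barrier} to $v_\eps$ with $d=1-\wx^2/L^2$, for which $\lambda=C/L^2$. Letting $L\to\infty$ and $\eps\to0$ gives $v\le0$, which is \eqref{eq:global}.

By \eqref{eq:S} we may take $f_t=\frac12|z_t-Q_{g_t}(\pi_t)|$. This function tends to zero uniformly. It is bounded by $C\wx^{-2\tau-2}$, which is integrable because $2\tau+2>n$.
\end{proof}

\section{Harmonic coordinates and the averaged charges}\label{sec:charges}

In this section $t>0$ is fixed, and constants may depend on it. Fix $\sigma\ne1$ with $\frac{n-2}2<\sigma<\tau$, and let $\cA_L=\{L\le r\le2L\}$. A \emph{cutoff family} is a family of functions $\varphi_L$, equal to $1$ for $r\le L$ and to $0$ for $r\ge2L$, with $|\partial^j\varphi_L|\le C_jL^{-j}$ for all $j$.

The first lemma uses a backward heat flow of the test function, an idea taken from \cite{BG2}.

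\begin{lemma}\label{lem:time}
For the cutoff family $\varphi_L=\sum_{j=0}^n\frac{(-t)^j}{j!}\Delta^j\eta_L$,
$$
|\sE(g_t;\varphi_L)-\sE(g;\eta_L)|+|\sP(\pi_t;\varphi_L)-\sP(\pi;\eta_L)|\le CL^{n-2-2\tau}.
$$
\end{lemma}

\begin{proof}
Define $\varphi_{L,s}$ by the same formula with $s\in[0,t]$ in place of $t$. Then $(\partial_s+\Delta)\varphi_{L,s}=\frac{(-s)^n}{n!}\Delta^{n+1}\eta_L$. Differentiate $\sE(g_s;\varphi_{L,s})$ and $\sP(\pi_s;\varphi_{L,s})$ in $s$ using \eqref{eq:structure}, and integrate by parts. For large $L$, the linear terms contribute $O(L^{-n-3})$. The other terms are bounded by a constant times
$$
\int_0^t\!\!\int_{\cA_L}\Bigl(L^{-1}\bigl(L^{-1}|h|+|\partial h|\bigr)+L^{-1}|\pi|+|\partial\pi|\Bigr)^2 .
$$
Covering $\cA_L$ by balls of radius $\sqrt T$ and using Proposition~\ref{prop:flow}(2), we see that this is $O(L^{n-2-2\tau})$.
\end{proof}

\begin{lemma}\label{lem:gauge}
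There is a chart $y=x+\xi$ near infinity, harmonic for $g_t$, in which $h=g_t-\delta$ and $\pi_t$ satisfy
\begin{equation}\label{eq:ydecay}
|\partial^jh|\le C_j|y|^{-\sigma},\qquad|\partial^j\pi_t|\le C_j|y|^{-\tau-1}\qquad(j\ge0).
\end{equation}
Here $|\xi|/r+|\partial\xi|=O(r^{-\sigma})$. For every cutoff family, the charges $\sE^y,\sP^y$ computed in this chart satisfy
\begin{equation}\label{eq:gauge}
|\sE^y(g_t;\varphi_L)-\sE(g_t;\varphi_L)|+|\sP^y(\pi_t;\varphi_L)-\sP(\pi_t;\varphi_L)|\le CL^{n-2-2\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
Take $p>n/(\tau-\sigma)$. The weight $(1+r)^{\sigma p}$ is in the Muckenhoupt class $A_p$, so $\mathcal T=\partial\Delta^{-1}\dv$ is bounded on the corresponding weighted $L^p$ space \cite[Chapter~V]{Stein}. Write $\sqrt{\det g_t}\,g_t^{-1}=I-B$ on the end. Cut $B$ off so that it is defined on $\R^n$, is unchanged near infinity, and is small in $L^\infty$. It lies in the weighted space, so a Neumann series solves
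$$
\partial\xi=\mathcal T(B+B\partial\xi).
$$
This says that $x+\xi$ is $g_t$-harmonic near infinity. Schauder estimates on unit balls and \eqref{eq:der} give $|\partial^j\partial\xi|\le C_jr^{-\sigma}$. After adding a constant to $\xi$ we also have $|\xi|\le Cr^{1-\sigma}$. Hence $y$ is a chart near infinity, and \eqref{eq:ydecay} holds.

The components in the two charts are related by
$$
h^x_{ij}(x)=h^y_{ij}(y(x))+\partial_i\xi_j+\partial_j\xi_i+O(r^{-2\sigma}),\qquad \pi^x(x)=\pi^y(y(x))+O(r^{-2\sigma-1}).
$$
The tensor $\partial_i\partial_j\varphi_L-\delta_{ij}\Delta\varphi_L$ is compactly supported and divergence free. So for every $L$,
$$
\int(\partial_i\xi_j+\partial_j\xi_i)(\partial_i\partial_j\varphi_L-\delta_{ij}\Delta\varphi_L)\,dx=0 .
$$
In the remaining integrals we change variables from $x$ to $y$. The Jacobian is $1+O(L^{-\sigma})$, and $\partial^j\varphi_L(x)-\partial^j\varphi_L(y)=O(L^{-j-\sigma})$. All errors are therefore quadratic, and \eqref{eq:gauge} follows.
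\end{proof}

\begin{proposition}\label{prop:energy}
In the chart $y$ we have $\partial h\in L^2$ and $J_t\in L^1$ near infinity. The limits $E$ and $P$ in Theorem~\ref{thm:main} exist and do not depend on $\eta$. Moreover $\sE^y(g_t;\eta_L)\to E$ and $\sP^y(\pi_t;\eta_L)\to P$.
\end{proposition}

\begin{proof}
We work in the chart $y$ and drop the index $t$. Let $\ell=\log\sqrt{\det g}$ and $B=I-e^\ell g^{-1}$, so that $\partial_jB^{ij}=0$. In harmonic coordinates,
$$
R_g=-\Delta_g\ell+g^{ij}\Gamma^a_{ib}\Gamma^b_{ja},\qquad \partial_i\partial_jg^{ij}=e^\ell\Delta_ge^{-\ell}=-\Delta_g\ell+|\nabla\ell|_g^2 .
$$
Write $\equiv$ for equality up to $O(|h||\partial h|^2)$. Since $\partial B=\partial h-\partial\ell\,I+O(|h||\partial h|)$ and $B$ is divergence free,
\begin{align*}
g^{ij}\Gamma^a_{ib}\Gamma^b_{ja}&\equiv-\tfrac14|\partial h|^2+\tfrac12\partial_ah_{ib}\,\partial_bh_{ia},\\
\partial_ah_{ib}\,\partial_bh_{ia}&\equiv\partial_aB^{ib}\partial_bB^{ia}+|\partial\ell|^2=\partial_a\partial_b(B^{ia}B^{ib})+|\partial\ell|^2 .
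\end{align*}
Put
$$
G=g^{-1}-I+2B+\tfrac12B^2=h-(\tr h)I+O(|h|^2).
$$
Extend $G$ smoothly to $\R^n$, and let $\rho=\partial_i\partial_jG^{ij}$. Near infinity the identities above give
$$
\rho\equiv R_g+\tfrac14|\partial h|^2+\tfrac12|\partial\ell|^2 .
$$
Hence, by \eqref{eq:global},
\begin{equation}\label{eq:rho}
\rho\ge2|J|+\tfrac18|\partial h|^2-C|y|^{-2\tau-2}
\end{equation}
near infinity. In particular $\rho^-\in L^1$. Integration by parts gives, for every cutoff family,
\begin{equation}\label{eq:rhoE}
\int\varphi_L\rho\,dy=2(n-1)\omega\,\sE^y(g_t;\varphi_L)+O(L^{n-2-2\sigma}).
\end{equation}

Take the family of Lemma~\ref{lem:time}, for which $\varphi_L=\eta_L+O(L^{-2})$. By Lemmas~\ref{lem:time} and~\ref{lem:gauge} and the hypothesis of Theorem~\ref{thm:main}, the left side of \eqref{eq:rhoE} is bounded above. So $m(L)=\int_{|y|\le L}|\rho|$ satisfies
$$
m(L)\le C+CL^{-2}m(2L)
$$
for all large $L$. Since $\rho$ is bounded, $m(L)\le CL^n$. Finitely many applications of the last inequality show that $m$ is bounded.

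Thus $\rho\in L^1$, and \eqref{eq:rho} gives $\partial h\in L^2$ and $J\in L^1$. As $\pi\in L^2$, also $\partial_j\pi^{ij}=J^i+\Gamma*\pi\in L^1$. By dominated convergence, $\sE^y(g_t;\varphi_L)$ and $\sP^y(\pi_t;\varphi_L)$ have limits that are the same for all cutoff families. Lemmas~\ref{lem:time} and~\ref{lem:gauge} identify these with the limits of $\sE(g;\eta_L)$ and $\sP(\pi;\eta_L)$, for any $\eta$.
\end{proof}

\section{Approximation by classical data}\label{sec:density}

Call smooth data on $M$ \emph{classical} if, in some chart $y$ at infinity and for all $j\ge0$,
$$
\partial^j(g-\delta)=O(|y|^{2-n-j}),\qquad\partial^jk=O(|y|^{1-n-j}),\qquad\partial^j(\mu,J)=O(|y|^{2-2n-j}).
$$
The following is a $C^0$ counterpart of the density theorems of \cite{CS,EHLS}.

\begin{proposition}\label{prop:density}
There are classical data $(g_j,k_j)$ that satisfy the dominant energy condition, converge uniformly to $(g,k)$, and obey $|k_j|\le C\wx^{-\tau-1}$ with $C$ independent of $j$. Their ADM energies and momenta converge to $E$ and $P$.
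\end{proposition}

\begin{proof}
Let $\theta>0$ be small. Fix $t$ such that $\|f_t\|_*\le\theta$ and $(g_t,\pi_t)$ is uniformly $\theta$-close to $(g,\pi)$. We work in the chart $y$ of Lemma~\ref{lem:gauge}. Let $\chi=\eta_L(y)$, extended by $1$ to the rest of $M$, and let $\cA_L=\{L\le|y|\le2L\}$. Call a family of functions \emph{negligible} if its norm $\|\cdot\|_*$ tends to zero as $L\to\infty$ with $t$ fixed, and each member is $O(|y|^{2-2n})$ at infinity.

\smallskip
\emph{Step 1: cutting off.} Let $U$ be the Newtonian potential with $\Delta U^i=-\pi_t^{ij}\partial_j\chi$, and put
$$
\Sigma^{ij}=\partial_iU^j+\partial_jU^i-(\partial_lU^l)\delta^{ij}.
$$
Then $\partial_j\Sigma^{ij}=-\pi_t^{ij}\partial_j\chi$, and for large $L$
$$
|\Sigma|\le CL^{-\tau-1}\min\{1,(L/|y|)^{n-1}\},
$$
with $C$ independent of $t$. In particular $\Sigma\to0$ in $L^2\cap L^\infty$. Fix a cutoff $\zeta$ equal to $1$ near infinity and supported where $|\xi|/r+|\partial\xi|\le\frac12$. Define
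$$
g'=\delta+\chi h,\qquad \pi'=\chi\pi_t+\zeta\Sigma,
$$
with $(g',\pi')=(g_t,\pi_t)$ on the rest of $M$, and let $k'$ correspond to $\pi'$. These data converge uniformly to $(g_t,\pi_t)$ as $L\to\infty$. Since $\tau+1<n-1$, we have $|k'|\le C\wx^{-\tau-1}$ with $C$ independent of $t$ and of large $L$.

By Proposition~\ref{prop:energy}, the function $|\partial h|+|h|/L+|\pi_t|$, restricted to $\cA_L$, tends to zero in $L^2\cap L^\infty$. The Christoffel symbols $\Gamma'$ of $g'$ are bounded in $L^2\cap L^\infty$ on the support of $\zeta$. We have
$$
(J')^i=\chi J_t^i+\Sigma^{ij}\partial_j\zeta+(\Gamma'-\Gamma)*\chi\pi_t+\Gamma'*\zeta\Sigma,
$$
and $J_t\in L^1\cap L^\infty$. Therefore $|J'|_{g'}-\chi|J_t|_{g_t}$ is negligible. So is $Q_{g'}(\pi')-\chi Q_{g_t}(\pi_t)$.

Next write $R_{g_t}=\partial_lV^l+O(|\partial h|^2)$, where
$$
V^l=g^{ij}\Gamma^l_{ij}-g^{il}\Gamma^j_{ij}=\partial_jh_{jl}-\partial_l\tr h+O(|h||\partial h|).
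$$
Define $V'$ in the same way from $g'$. The field $Z=V'-\chi V$ is supported in $\cA_L$, and $|Z|\le C(|\partial h|+|h|/L)$. Up to a negligible function, $R_{g'}-\chi R_{g_t}$ equals $\partial_lZ^l+V^l\partial_l\chi$, and hence equals
$$
\mathcal D=\dv_{g'}Z+\frac{V^l\partial_l\chi}{\sqrt{\det g'}} .
$$
By \eqref{eq:S} we conclude that
\begin{equation}\label{eq:cut}
\mu'-|J'|\ge\tfrac12\mathcal D-\chi f_t-(\text{negligible}).
\end{equation}
Moreover,
\begin{equation}\label{eq:intD}
\int\mathcal D\,dv_{g'}=-2(n-1)\omega\,\sE^y(g_t;\eta_L)+O\bigl(L^{\frac n2-1-\sigma}\bigr)\longrightarrow-2(n-1)\omega E .
\end{equation}

\smallskip
\emph{Step 2: removing $\mathcal D$.} In Steps 2 and 3, differential operators refer to $g'$. For $\tilde g=e^{2\phi}g'$ and $\tilde k=e^\phi k'$ one has $e^{2\phi}|\tilde J|_{\tilde g}=|J'+(n-1)k'(\nabla\phi,\cdot)|$. Together with the conformal law for the scalar curvature, this gives
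\begin{equation}\label{eq:conf}
e^{2\phi}(\tilde\mu-|\tilde J|)\ge\mu'-|J'|-(n-1)\Bigl(\Delta\phi+\tfrac{n-2}2|\nabla\phi|^2+|k'||\nabla\phi|\Bigr).
\end{equation}
Let $\phi_1$ be the decaying solution of $2(n-1)\Delta\phi_1=\mathcal D$. Testing with $\phi_1$ and using the Sobolev inequality,
$$
\|\nabla\phi_1\|_{L^2}\le C\|Z\|_{L^2}+C\|V\|_{L^2(\cA_L)}\|\partial\chi\|_{L^n}\longrightarrow0 .
$$
By \eqref{eq:ydecay}, $\mathcal D\to0$ uniformly and $g'$ is bounded in $C^1$ independently of $L$. Local elliptic estimates then show that $\phi_1$ and $\nabla\phi_1$ tend to zero uniformly. Near infinity $\phi_1$ is a Euclidean harmonic function. Hence $|\nabla\phi_1|^2+|k'||\nabla\phi_1|$ is negligible.

Fix $L$ large. For $\phi=\phi_1+\phi_2$, the inequalities \eqref{eq:cut} and \eqref{eq:conf} give
\begin{equation}\label{eq:conf2}
e^{2\phi}(\tilde\mu-|\tilde J|)\ge-f-(n-1)\bigl(\Delta\phi_2+(n-2)|\nabla\phi_2|^2+|k'||\nabla\phi_2|\bigr),
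\end{equation}
where $f\ge0$ is continuous, $f=O(|y|^{2-2n})$, and $\|f\|_*\le2\theta$.

\smallskip
\emph{Step 3: restoring the energy condition.} Since $k'=O(|y|^{1-n})$, we can choose a compact set $K$ and a smooth function $F$ with
$$
F\ge2f+2|k'|^2\mathbf 1_{M\setminus K},\qquad\|F\|_*\le C\theta,
$$
such that $F$ is a constant multiple of $|y|^{2-2n}$ near infinity. Choose $b\in C_c^\infty(M)$ with $0\le b\le C\wx^{-\tau-1}$ and $b\ge|k'|$ on $K$, and then $\beta>0$ with $\|\beta b\|_*\le\theta$.

Lemma~\ref{lem:drift} provides $w\ge0$ with $-\Delta w\ge F+b|\nabla w|$ and
$$
\|w\|_{L^\infty}+\|\Delta w\|_{L^1}\le C\theta,
$$
where $C$ does not depend on $t$ or $L$. Put $\phi_2=\frac1n\log(1+nw)$. For small $\theta$ we have $nw\le1$, so
$$
-\Delta\phi_2\ge\tfrac12F+b|\nabla\phi_2|+n|\nabla\phi_2|^2 .
$$
Also $|k'||\nabla\phi_2|\le b|\nabla\phi_2|+|k'|^2\mathbf 1_{M\setminus K}+|\nabla\phi_2|^2$. Thus the right side of \eqref{eq:conf2} is non-negative, and $(\tilde g,\tilde k)$ satisfies the dominant energy condition.

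Near infinity, $g'=\delta$, the tensor $\pi'=\Sigma$ is harmonic and divergence free, and $w$ is a decaying harmonic function plus a multiple of $|y|^{4-2n}$. So $(\tilde g,\tilde k)$ is classical. Its ADM charges are
$$
\tilde E=-\frac1\omega\int(\Delta\phi_1+\Delta w)\,dv_{g'},\qquad
\tilde P^i=\frac1{(n-1)\omega}\int\partial_j\Sigma^{ij}\,dy=\sP^{y,i}(\pi_t;\eta_L).
$$
By \eqref{eq:intD} and Proposition~\ref{prop:energy}, they are within $C\theta$ of $E$ and $P$ if $L$ was taken large enough. Now let $\theta\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We use two facts about classical data on $M$ that satisfy the dominant energy condition.

The first is the inequality $E\ge|P|$. See \cite{EHLS} for $n\le7$, \cite{Witten,PT} for spin manifolds, and \cite{HKLZ} in general.

The second is Witten's argument on a spin manifold \cite{Witten,PT}, \cite[Chapter~8]{Lee}. Give the bundle $\R\nu\oplus TM$ the Lorentz metric $\langle\cdot,\cdot\rangle$ in which $\nu$ is a unit timelike normal, and the metric connection
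$$
\hat\nabla_Y(N\nu+X)=\bigl(dN(Y)+k(Y,X)\bigr)\nu+\nabla_YX+Nk(Y).
$$
It lifts to spinors, where $|\hat\nabla\psi-\nabla\psi|\le C|k||\psi|$. For every constant unit spinor $\psi_\infty$ at infinity there is a spinor $\psi$ tending to $\psi_\infty$ with
\begin{equation}\label{eq:witten}
\int|\hat\nabla\psi|^2\le C_n(E+|P|),\qquad\dv\operatorname{Re}\langle\hat\nabla\psi,\psi\rangle\ge0 .
\end{equation}
The Dirac current $\cV_\psi$ is a section of $\R\nu\oplus TM$ with $|\cV_\psi|\le C|\psi|^2$ and $|\hat\nabla\cV_\psi|\le C|\psi||\hat\nabla\psi|$. The currents of constant spinors span $\R^{1,n}$. Absolute values here refer to the positive definite metrics.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Propositions~\ref{prop:energy} and~\ref{prop:density} and the first fact. For part (2), let $(g_j,k_j)$ be given by Proposition~\ref{prop:density}, so that $E_j,P_j\to0$.

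\smallskip
\emph{Step 1: the Witten spinors are uniformly bounded.} Let $\psi_j$ be as in \eqref{eq:witten}, and put $u_j=|\psi_j|-1$. With $b=C\wx^{-\tau-1}\in L^2\cap L^n$, Kato's inequality gives
$$
|Du_j|\le F_j+b|u_j|,\qquad\|F_j\|_{L^2}\le C .
$$
We claim that $\|Du_j\|_{L^2}$ is bounded. Otherwise we divide by this norm and pass to a weak limit $u\in L^{2^*}$. Since $b\in L^n$, the products $bu_j$ converge strongly in $L^2$. Hence $\|bu\|_{L^2}\ge1$ and $|Du|\le b|u|$. As $b$ is integrable along rays, the oscillation of $\log(|u|+\eps)$ on $M$ is bounded independently of $\eps$. So $\inf|u|>0$, which contradicts $u\in L^{2^*}$.

Thus $u_j$ is bounded in $L^{2^*}$. By \eqref{eq:witten}, $\dv(\nabla|\psi_j|^2+\mathbf b_j|\psi_j|^2)\ge0$ for uniformly bounded vector fields $\mathbf b_j$. Moser's estimate \cite[Theorem~8.17]{GT} on unit balls gives $|\psi_j|\le C$.

\smallskip
\emph{Step 2: a limit frame.} Taking linear combinations of Dirac currents, we obtain uniformly bounded sections $\cV_j^A=N_j^A\nu+X^A_j$, $0\le A\le n$. They tend to the standard basis at infinity, and $\|\hat\nabla\cV_j^A\|_{L^2}\to0$. Let $m^{AB}$ be the Minkowski matrix. The Lorentz metric and the volume form of the bundle are parallel, so the Sobolev inequality gives
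\begin{equation}\label{eq:gram}
\langle\cV^A_j,\cV^B_j\rangle-m^{AB}\to0,\qquad\det(\cV_j^A)-1\to0\qquad\text{in }L^{2^*}.
\end{equation}
Let $\vartheta^A_j=g_j(X_j^A,\cdot)$. Since $k_j$ is symmetric,
$$
dN_j^A+k_j(X_j^A,\cdot)\to0,\qquad d\vartheta_j^A\to0,\qquad\dv_{g_j}X_j^A+N_j^A\tr_{g_j}k_j\to0\qquad\text{in }L^2 .
$$
Along a subsequence, $N_j^A\to N^A$ in $L^2_{\rm loc}$ and $\vartheta_j^A\rightharpoonup\vartheta^A$. By the div--curl lemma \cite{Murat} and the uniform convergence of $g_j$, the densities $|\vartheta^A_j|_{g_j}^2dv_{g_j}$ converge to $|\vartheta^A|_g^2dv_g$ as distributions. So $\vartheta^A_j\to\vartheta^A$ strongly in $L^2_{\rm loc}$.

By \eqref{eq:gram}, the bounded limit sections $\cV^A$ form a positively oriented orthonormal basis at almost every point. They satisfy
$$
d\vartheta^A=0,\qquad dN^A=-k(X^A,\cdot),\qquad\dv_gX^A=-N^A\tr_gk .
$$

\smallskip
\emph{Step 3: the embedding.} On the universal cover $\tilde M$, write $\vartheta^A=d\mathbf x^A$ and $\mathbf n^A=-N^A$. The maps $\mathbf x,\mathbf n\colon\tilde M\to\R^{1,n}$ are Lipschitz, and $\mathbf n$ is bounded. Almost everywhere, $Y\mapsto(\langle\cV^A,Y\rangle)_A$ is a linear isometry of fixed orientation. It sends $\nu$ to $\mathbf n$ and restricts to $d\mathbf x$ on tangent vectors. Thus $\mathbf x$ induces the metric $g$, the vector $\mathbf n$ is its unit normal, and
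\begin{equation}\label{eq:weingarten}
d\mathbf n=d\mathbf x\circ k,\qquad\Delta_g\mathbf x=(\tr_gk)\,\mathbf n .
\end{equation}

Fix $p\in\tilde M$, and take coordinates with $g(p)=\delta$. Project $\mathbf x$ orthogonally to $\mathbf n(p)^\perp$. Since $g$ and $\mathbf n$ are continuous, near $p$ the differential of this map is almost everywhere as close as we like to the isometries of one orientation. For $n\ge3$, a nonconstant quasiregular map with dilatation sufficiently close to $1$ is a local homeomorphism \cite[Theorem~4.6]{MRV}. Its local inverse is quasiconformal with bounded differential, hence Lipschitz. So $\mathbf x$ maps a neighborhood of $p$ bi-Lipschitz onto a graph of small slope over $\mathbf n(p)^\perp$.

It follows that $\Pi=(\mathbf x^1,\dots,\mathbf x^n)$ is a locally bi-Lipschitz local homeomorphism. Since $\Pi^*\delta=g+(d\mathbf x^0)^2\ge g$ and $g$ is complete, segments lift under $\Pi$. So $\Pi$ is a covering map, hence a homeomorphism onto $\R^n$. The end of $M$ is simply connected, so it has $|\pi_1(M)|$ disjoint lifts. As $\R^n$ has one end, $\tilde M=M$.

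The image of $\mathbf x$ is the graph of $\mathbf x^0\circ\Pi^{-1}$. The gradient of this function is $(\mathbf n^1,\dots,\mathbf n^n)/\mathbf n^0$, which is locally Lipschitz and has norm less than $1$. By \eqref{eq:weingarten} the second fundamental form is $k$. If $(g,k)$ is smooth, then \eqref{eq:weingarten} and elliptic regularity show that $\mathbf x$ is smooth.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Condition \eqref{eq:decay} holds for some $\tau>(n-2)/2$, and $|\sE(g;\eta_L)|\le CL^{n-2}\sup_{\cA_L}|g-\delta|\to0$. Apply Theorem~\ref{thm:main}(2).
\end{proof}

\appendix

\section{A localized Koch--Lamm estimate}

\begin{lemma}\label{lem:KL}
There are $\eps_1,C_1>0$, depending only on $n$, and $T_0=T_0(\bar g,\beta)>0$ with the following property. Let $T\le T_0$. Let $u$ be a smooth function or two-tensor with bounded derivatives on $M\times[0,T]$ that solves
$$
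(\partial_t-\bar\Delta)u=D\cdot(a\,Du+b\,u+f_1)+b'Du+c\,u+f_0,
$$
where $\|a\|_{L^\infty}+\|b\|_{Y_1^0}+\|b'\|_{Y_1^0}+\|c\|_{Y_0^0}\le\eps_1$. Then
$$
\|u\|_{X^\beta}\le C_1\bigl(\|\wx^\beta u(0)\|_{L^\infty}+\|f_0\|_{Y_0^\beta}+\|f_1\|_{Y_1^\beta}\bigr).
$$
\end{lemma}

\begin{proof}
On Euclidean space, with $\beta=0$ and $a,b,b',c$ equal to zero, this is \cite[Lemma~4.2]{KL}. By \eqref{eq:product}, small coefficients can be absorbed. So the lemma holds on $\R^n$ for $\beta=0$.

Cover $M$ by uniformly controlled coordinate balls $U_\alpha$ on which $|\bar g-\delta|\le\eps_1$ and $\wx^\beta$ varies by at most a factor $2$. Choose cutoffs $\zeta_\alpha\in C_c^\infty(U_\alpha)$, with uniformly bounded derivatives, such that every ball of radius $\sqrt{T_0}$ lies in some set $\{\zeta_\alpha=1\}$. The components of $\zeta_\alpha u$ solve a Euclidean system of the same form.

The additional terms contain a derivative of $\zeta_\alpha$, a Christoffel symbol of $\bar g$, or a derivative of one of these. By \eqref{eq:product}, their norms are at most $C(\bar g,\beta)\sqrt T$ times the norms of $u$ and $f_1$ over $U_\alpha$. Apply the Euclidean estimate to $\zeta_\alpha u$, multiply by $\min\{\sup_{U_\alpha}\wx^\beta,N\}$, and take the supremum over $\alpha$. For small $T_0$ the additional terms are absorbed. Finally let $N\to\infty$.
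\end{proof}

\section{A barrier lemma}

Localizations of this kind are used in \cite{Bamler,LT}. We include a short proof of the version we need.

\begin{lemma}\label{lem:barrier}
Let $g_t\ge\frac12\bar g$. Let $v$ be smooth on $M\times(0,T]$, with $(\partial_t-g^{ab}D_aD_b)v\le0$ and $v\le A/t$. Let $d\le1$ be a smooth function such that $U=\{d>0\}$ is precompact and $|Dd|^2+|D^2d|\le\lambda$ on $U$. If $\limsup_{t\to0}\sup_{\overline U}v\le0$, then
$$
v\le C_nA\lambda^2\,t\,d^{-4}\qquad\text{on }U\times(0,T].
$$
\end{lemma}

\begin{proof}
On $U$ we have $(\partial_t-g^{ab}D_aD_b)(td^{-4})\ge d^{-4}(1-Ktd^{-2})$, where $K=C_n\lambda$. So $\Psi=AK^2td^{-4}$ is a supersolution on $\Omega=\{d>\sqrt{Kt}\}$. On the rest of $U\times(0,T]$ we have $\Psi\ge A/t\ge v$. The maximum principle on $\Omega\cap\{t\ge s\}$ gives
$$
v-\Psi\le\max\Bigl\{0,\ \sup_{\overline U}v(\cdot,s)\Bigr\}.
$$
Let $s\to0$.
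\end{proof}

\section{An elliptic equation with a gradient term}

\begin{lemma}\label{lem:drift}
Let $g'$ be a smooth metric on $M$ with $\frac12\bar g\le g'\le2\bar g$. Let $b\in C_c^\infty(M)$ satisfy $0\le b\le b_0\wx^{-\tau-1}$, where $\tau>(n-2)/2$. Let $F\ge0$ be smooth, integrable, and tend to zero at infinity, and let $\beta>0$. Then
$$
-\Delta_{g'}w=F+b\sqrt{|\nabla w|^2+\beta^2}
$$
has a smooth solution $w\ge0$ that tends to zero at infinity and satisfies
$$
\|w\|_{L^\infty}+\|\Delta_{g'}w\|_{L^1}\le C(\bar g,b_0,\tau)\,\|F+\beta b\|_* .
$$
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the completion of $C_c^\infty(M)$ in the norm $\|\nabla w\|_{L^2}$, and let $C_S$ be its Sobolev constant. The map
$$
\mathcal Kw=(-\Delta_{g'})^{-1}\bigl(F+b\sqrt{|\nabla w|^2+\beta^2}\bigr)
$$
is continuous and compact on $\mathcal H$, because $b$ has compact support. If $w=s\mathcal Kw$ with $0\le s\le1$, then $w\ge0$ and $-\Delta_{g'}w\le F_1+b|\nabla w|$, where $F_1=F+\beta b$.

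We bound such $w$ by the level-set splitting of Bottaro--Marina \cite{BM}. Choose levels $\infty=c_0>c_1>\dots>c_N=0$ such that the $L^n$ norm of $b$ on each set $\{c_j<w<c_{j-1},\ \nabla w\ne0\}$ is at most $1/(2C_S)$. The number $N$ is bounded in terms of $C_S\|b\|_{L^n}$. Test the inequality with $w_j=\min\{(w-c_j)^+,\,c_{j-1}-c_j\}$. Since $\nabla w=\sum_{i\le j}\nabla w_i$ where $w_j\ne0$, we get
$$
\|\nabla w_j\|_{L^2}\le C_S\|F_1\|_{L^{2n/(n+2)}}+\tfrac12\sum_{i\le j}\|\nabla w_i\|_{L^2}.
$$
By induction on $j$, $\|\nabla w\|_{L^2}\le C\|F_1\|_*$.

Schaefer's fixed point theorem now gives a solution, which is smooth by elliptic regularity. Moser's estimate \cite[Theorem~8.17]{GT} on unit balls gives the bound for $\|w\|_{L^\infty}$ and the decay at infinity. Finally, $\|\Delta_{g'}w\|_{L^1}\le\|F_1\|_{L^1}+\|b\|_{L^2}\|\nabla w\|_{L^2}$.
\end{proof}

\end{document}
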